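\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Generalized boundary rigidity and singular area minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the determination of a smooth Riemannian manifold of dimension $n+1\ge 4$ from the least areas of hypersurfaces spanning regions of its boundary. We prove that a compact manifold with strictly mean convex boundary and no closed minimal hypersurfaces is determined by these areas, among all compact manifolds, if and only if it has no shadow, that is, no open set which the minimizers can avoid. There is no upper bound on the dimension. The minimizers may be singular, degenerate and nonunique.

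This follows from a theorem with no hypothesis on the interior, not even compactness or completeness: the least areas of regions in one strictly mean convex boundary patch determine the ambient curvature and all its derivatives along a minimizer of each such region. The main new tool is a linearization of Plateau's problem that needs no analysis near the singularities. For almost every boundary the minimizer responds linearly to perturbations, and its Jacobi operator has a symmetric Green kernel whose values near the boundary are determined by the least areas.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the question of how much of a Riemannian manifold $(M,g)$ with boundary can be seen from the areas of solutions of Plateau's problem. Manifolds and metrics are $C^\infty$, and $\dim M=n+1$ with $n\ge3$. For a Borel set $A\subset\p M$ of finite area and a set $E\subset M$ of finite perimeter, put
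\begin{equation}\label{eq:S}
\cP_A(E)=\mathrm{Per}(E;M^{\Int})+\int_{\p M}|1_E-1_A|\,d\mathcal H^n,
\qquad S(A)=\inf_E\cP_A(E).
\end{equation}
Thus $S(A)$ is the least area of a hypersurface that has boundary $\p A$ and is homologous to $A$. We ask whether the function $S$ determines $(M,g)$. This is the least area form of the generalized boundary rigidity problem \cite{ABN,BCFK,BLST}.

A \emph{region} in an open set $\Gamma\subset\p M$ is an open set $A\Subset\Gamma$ with smooth boundary. A \emph{minimizer} for $A$ is a set $E$ attaining the infimum in \eqref{eq:S}. We write $\p E$ for the closure of its reduced boundary in $M^{\Int}$. If $\Gamma$ is strictly mean convex, then near $\p A$ the set $\p E$ is a smooth hypersurface with boundary $\p A$. In the interior it may have singularities when $n\ge7$. The \emph{anchored part} $\Sigma(E)$ is the union of those components of the regular part of $\p E\cap(M^{\Int}\cup\Gamma)$ that meet $\p A$. It is a minimal hypersurface with boundary $\p A$, in general noncompact. Its Jacobi operator is
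\begin{equation}\label{eq:L}
L=-\Delta_h-|\II|^2-\mathrm{Ric}(\nu,\nu),
\end{equation}
where $h$ is the induced metric, $\nu$ is the unit normal pointing out of $E$, and $\II=\nabla\nu$ is the shape operator.

\subsection{Determining a metric from least areas}

There is an evident obstruction to uniqueness.

\begin{Definition}
A nonempty open set $U\subset M^{\Int}$ is a \emph{$\Gamma$-shadow} if every region in $\Gamma$ has a minimizer $E$ with $\p E\cap U=\emptyset$. When $\Gamma=\p M$ we call it a \emph{shadow}.
\end{Definition}

Increasing the metric inside a shadow leaves $S$ unchanged. Our first theorem says that, in the absence of closed minimal hypersurfaces, there is no other obstruction. By a \emph{closed minimal hypersurface} we mean the compact support of a nonzero stationary integral $n$-varifold in $M^{\Int}$ that is smooth outside a closed set of dimension at most $n-7$.

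\begin{Theorem}\label{thm:global}
Let $(M_1,g_1)$ be a compact connected manifold of dimension $n+1\ge4$, with nonempty strictly mean convex boundary and without closed minimal hypersurfaces. The following are equivalent.
\begin{enumerate}
\item[(a)] $M_1$ has no shadow.
\item[(b)] If $(M_2,g_2)$ is any compact connected manifold and $\iota\colon\p M_1\to\p M_2$ is a diffeomorphism with $S_2(\iota A)=S_1(A)$ for all regions $A$, then $\iota$ extends to an isometry $M_1\to M_2$.
\end{enumerate}
\end{Theorem}

Nothing is assumed in (b) about the topology of $M_2$, its boundary metric or its convexity. Condition (a) holds, for example, if a dense set of points lies on minimizers that are unique for their regions.

The remaining results allow shadows, closed minimal hypersurfaces and partial data. They use the following hypothesis.
\begin{itemize}
\item[(H)] $(M_1,g_1)$ and $(M_2,g_2)$ have dimension $n+1\ge4$. Two strictly mean convex open sets $\Gamma_j\subset\p M_j$ are identified with one manifold $\Gamma$ by a diffeomorphism, and $S_1(A)=S_2(A)$ for all regions $A$ in $\Gamma$.
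\end{itemize}
Under (H) the two metrics induced on $\Gamma$ agree (Proposition \ref{prop:jets}). Hence for $x\in\Gamma$ there is an isometry $P_\Gamma\colon T_xM_1\to T_xM_2$ that fixes $T_x\Gamma$ and matches the inward normals. Let $R_j$ be the curvature tensor of $g_j$.

\begin{Theorem}\label{thm:each}
Assume \textup{(H)}, and let $M_1,M_2$ be compact with strictly mean convex boundaries. For every region $A$ in $\Gamma$ there are minimizers $E_j\subset M_j$ and an isometry $\Phi\colon\Sigma(E_1)\to\Sigma(E_2)$ that fixes $\p A$ and preserves the shape operators. The extension $P$ of $d\Phi$ with $P\nu_1=\nu_2$ equals $P_\Gamma$ on $\p A$ and satisfies
\begin{equation}\label{eq:jets}
P^*\nabla^lR_2=\nabla^lR_1\qquad\text{for all }l\ge0.
\end{equation}
\end{Theorem}

In particular, the closure of $\Sigma(E_1)$ contains a singular point exactly when the closure of $\Sigma(E_2)$ does.

One can drop every assumption away from $\Gamma$. The manifolds may then be incomplete, so that minimizers end freely on an edge or a curvature singularity. Minimizers may also stick to concave parts of the boundary. To state the result, recall that the \emph{development} of a curve $\alpha$ in $M_1$ with $\alpha(0)\in\Gamma$ is the curve $\bar\alpha$ in $M_2$ with $\bar\alpha(0)=\alpha(0)$ and $\bar\alpha'=P(t)\alpha'$. Here $P(t)$ is the parallel transport of $P_\Gamma$ along $(\alpha,\bar\alpha)$.

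\begin{Theorem}\label{thm:arbitrary}
Assume only \textup{(H)}. For every region $A$ in $\Gamma$ there are minimizers $E_j\subset M_j$ with the following property. Let $\alpha\colon[0,1]\to\Sigma(E_1)$ be a smooth curve that leaves $\p A$ transversally to $\Gamma$. Suppose that its development $\bar\alpha$ exists on $[0,1]$, and that $\alpha(t)\in M_1^{\Int}$ and $\bar\alpha(t)\in M_2^{\Int}$ for $t>0$. Then $\bar\alpha$ lies in $\Sigma(E_2)$, and $P(t)$ satisfies \eqref{eq:jets} for all $t$.
\end{Theorem}

The isometries of Theorem \ref{thm:each} can be assembled on any part of $M_1$ that has no shadows and is swept out from $\Gamma$ by mean convex hypersurfaces.

\begin{Theorem}\label{thm:wedge}
In the setting of Theorem \ref{thm:each}, let $\tau\in C^\infty(M_1)$ and $\Omega=\{\tau<0\}$. Suppose that $\Omega\cap\p M_1\subset\Gamma$. Suppose also that in $\Omega$ one has $d\tau\ne0$ and each level set $\{\tau=t\}$ is strictly mean convex as the boundary of $\{\tau>t\}$. If $\Omega$ contains no $\Gamma$-shadow, then the identity of $\Omega\cap\p M_1$ extends to a local isometry $\Omega\to M_2$.
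\end{Theorem}

\subsection*{The Green kernel of a singular minimizer}

At a smooth, unique and strictly stable minimizer, the Hessian of $S$ gives the Dirichlet-to-Neumann map of \eqref{eq:L}. This observation underlies \cite{ABN,BCFK}. At a singular minimizer the implicit function theorem is unavailable, the potential in \eqref{eq:L} is unbounded, and it is not clear which condition Jacobi fields should satisfy on the singular set. We show that this condition need not be identified.

\begin{Theorem}[Informal statement; see Proposition \ref{prop:response} and Theorem \ref{thm:green}]
For almost every region in a strictly mean convex part of the boundary, the anchored part $\Sigma$ is unique and depends differentiably on the region. The Jacobi fields obtained in this way come from a symmetric Green kernel of $L$ defined on all of $\Sigma$.
\end{Theorem}

The proof uses two properties that singularities do not affect: $S$ is semiconcave, and perimeter is submodular. The first gives a second order expansion of $S$ almost everywhere. The second turns this expansion into a coercivity estimate on each compact subset of $\Sigma$.

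With Green kernels in hand we can apply the local theorem behind the recent solution of the smooth anisotropic Calder\'on problem \cite{OAI}, in the form given by C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU}. It is quoted as Theorem \ref{thm:local} and is an essential input. It yields a conformal map between the two minimizers. We have no higher derivatives of $S$ with which to remove the conformal factor. Instead we use that conformal maps solve a system of finite type. Any identity valid for all generic regions can then be differentiated once, which produces another such identity, and the step can be repeated.

\subsection{Motivation}

The problem was posed in dimension three by Alexakis, Balehowsky and Nachman \cite{ABN} as an analogue of boundary distance rigidity. In holography, the Ryu--Takayanagi formula \cite{RT} identifies $S(A)$, up to a constant, with the entanglement entropy of $A$. The formula involves the absolute minimum in \eqref{eq:S}, so jumps of the minimizer and shadows are part of the problem. Theorem \ref{thm:global} characterizes the bulk geometries without closed minimal hypersurfaces that the entropies determine. Theorem \ref{thm:wedge} is a corresponding statement for a subsystem.

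\subsection{Novelty of the results}

In \cite{ABN} a metric on the three-ball is recovered under foliation and thinness or near-flatness conditions. Bao, Cao, Fischetti and Keeler \cite{BCFK} gave a physical argument for regions foliated by two-dimensional extremal surfaces. The geometry of two-dimensional minimal surfaces is recovered in \cite{CLT}, and recovery of the full ambient metric is the subject of \cite{CLLT}. Busch, Liimatainen, Salo and Tzou \cite{BLST}, whose work prompted ours, treat every dimension $n+1\ge3$. They prove uniqueness and H\"older stability for small conformal perturbations of an analytic metric satisfying an ampleness condition. See also \cite{ALLS} for a finite dimensional family of boundary curves, \cite{GSUZ} for the linearized problem, and \cite{Chi} for general codimension.

As far as we know, earlier uniqueness theorems in the interior all work with smooth families of smooth minimal surfaces. Here no such family is assumed, and the metric is neither analytic, nor close to a known one, nor in a known conformal class. Singularities cannot be dismissed by a perturbation, since generic smoothness of minimizers has been established only in low dimensions \cite{HS85,CMSW}. The use of ordered minimizers and positive Jacobi fields goes back to Hardt and Simon \cite{HS85}, and a linear theory for isolated singularities is developed in \cite{Wan}. Our construction of the Green kernel uses no information about the singular set. For this reason it also covers the obstacles and edges allowed in Theorem \ref{thm:arbitrary}.

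We prove no stability estimate, and we do not treat $n=2$, where conformal maps are not of finite type. We also leave open whether closed minimal hypersurfaces can be allowed in Theorem \ref{thm:global}.

\subsection{Organization}

Section \ref{sec:lin} linearizes Plateau's problem at almost every region. Section \ref{sec:green} constructs the Green kernel and the conformal map. Theorems \ref{thm:each} and \ref{thm:arbitrary} are proved in Section \ref{sec:metric}, and Theorems \ref{thm:global} and \ref{thm:wedge} in Section \ref{sec:global}. Appendix \ref{sec:boundary}, which is independent of the linearization, contains the boundary determination.

\section{Least area functional and its linearization}\label{sec:lin}

In this section $(M,g)$ is arbitrary, $\Gamma\subset\p M$ is open and strictly mean convex, and all regions lie in $\Gamma$. We ignore regions with empty boundary, whose anchored parts are empty.

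\subsection{Minimizers}

We use the following standard facts. See \cite{Sim} for the interior theory.
\begin{enumerate}
\item[(M1)] Minimizers exist, and
\[
\cP_{A\cap A'}(E\cap E')+\cP_{A\cup A'}(E\cup E')\le\cP_A(E)+\cP_{A'}(E').
\]
Hence every region has a smallest minimizer $E(A)$, and $E(A)\subset E(A')$ if $A\subset A'$.
\item[(M2)] In $M^{\Int}$ the set $\p E$ is smooth outside a closed set of dimension at most $n-7$, and it satisfies local upper and lower density bounds. By mean convexity it remains locally minimizing when $M$ is extended across $\Gamma$. By the maximum principle \cite{SW}, $\p E\cap\Gamma=\p A$ and the trace of $E$ on $\Gamma$ is $A$. Near $\p A$ the set $\p E$ is a smooth hypersurface with boundary \cite{HS79,DS}, transversal to $\Gamma$ by the Hopf lemma.
\item[(M3)] Let $g_k\to g$ smoothly, with $g_k=g$ off a fixed compact set, and let $A_k\to A$ smoothly. Then minimizers $E_k$ for $(g_k,A_k)$ subconverge in $L^1_{\mathrm{loc}}$ to a minimizer $E$ for $(g,A)$. The sets $\p E_k$ converge to $\p E$ locally in Hausdorff distance in $M^{\Int}\cup\Gamma$. They converge smoothly and with multiplicity one near regular points, including the points of $\p A$ \cite{All}.
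\end{enumerate}

\begin{Lemma}\label{lem:half}
Let $E$ be a minimizer and let $F$ be a smooth immersion of a closed $n$-ball into $M^{\Int}$ with image in $\p E$. Then all points of the image are regular points of $\p E$.
\end{Lemma}

\begin{proof}
A tangent cone at such a point contains half of a hyperplane. The regular part of a minimizing cone is real-analytic, has full measure and is connected \cite{BG}. So the cone is a hyperplane and the point is regular.
\end{proof}

Let $\eta$ denote the outer unit conormal of $\Sigma(E)$ along $\p A$.

\begin{Lemma}\label{lem:conormal}
Two minimizers $E,E'$ for the same region that have the same conormal have the same anchored part, with the same normal.
\end{Lemma}

\begin{proof}
Let $U$ be the open set of points of $\Sigma(E)$ near which $E$ and $E'$ coincide. By uniqueness in the Cauchy problem for the minimal surface equation, $\p A\subset U$. If $U\ne\Sigma(E)$, some coordinate ball in $U$ has a boundary point $x\in\Sigma(E)\setminus U$. By Lemma \ref{lem:half}, $x$ is regular for $\p E'$. Near $x$ the two hypersurfaces are minimal graphs that agree on an open set. Unique continuation gives $x\in U$, a contradiction. Thus $\Sigma(E)\subset\Sigma(E')$, and the argument is symmetric.
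\end{proof}

\subsection{Generic regions}

Fix a region $A_0$ and product coordinates $(z,s)$ on $\Gamma$ near $\p A_0$, with $z\in\p A_0$ and $A_0=\{s<0\}$ there. For small $f\in C^\infty(\p A_0)$ let $A[f]$ be the nearby region bounded by $\{s=f(z)\}$. Choose linearly independent functions $e_1=1,e_2,\dots$ whose span $V$ is dense in $C^\infty(\p A_0)$, and let $V_m$ be the span of the first $m$. Give the cube $\mathcal Q=\prod_i(-\eps_i,\eps_i)$ the product of the normalized Lebesgue measures, and write its points as sums $\sum t_ie_i$. We take the $\eps_i>0$ so small that these sums converge in $C^\infty$ and lie in a prescribed neighborhood of $0$.

Let $E$ be a minimizer for $A=A[f_0]$. Move it by the diffeomorphism $s\mapsto s+f(z)$, cut off in a fixed neighborhood of $\p A_0$ in $M$. The first variation formula gives, for small $f\in V_m$,
\begin{equation}\label{eq:semi}
S(A[f_0+f])\le S(A[f_0])+\int_{\p A}\langle\eta,\p_s\rangle f+C_m|f|^2,
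\end{equation}
with $C_m$ independent of $f_0\in\mathcal Q$ and $E$. So $S$ is semiconcave on the slices parallel to $V_m$.

Call $f_0$, or the region $A[f_0]$, \emph{good} if there are a linear form $p$ and a symmetric bilinear form $\Lambda$ on $V$ such that on each $V_m$
\begin{equation}\label{eq:taylor}
S(A[f_0+f])=S(A[f_0])+p(f)+\tfrac12\Lambda(f,f)+o(|f|^2).
\end{equation}
By the theorems of Alexandrov and Fubini, almost every $f_0\in\mathcal Q$ is good. At a good point, every supergradient $p_f$ of the restriction of $S$ to $f_0+V_m$ at $f_0+f$ satisfies
\begin{equation}\label{eq:super}
p_f=p+\Lambda(f,\cdot)+o(|f|),
\end{equation}
see \cite[Theorem 14.25]{Vil}. In particular the integral in \eqref{eq:semi} equals $p(f)$. This determines $\langle\eta,\p_s\rangle$ and hence $\eta$. By Lemma \ref{lem:conormal}, \emph{all minimizers for a good region have the same anchored part}.

Let $\cG_0$ be the set of good points. Let $\cG_{l+1}$ consist of the $f_0\in\cG_l$ such that, for every $m$, almost every point of $(f_0+V_m)\cap\mathcal Q$ lies in $\cG_l$. By Fubini's theorem $\cG=\bigcap_l\cG_l$ has full measure. We call its points \emph{generic}. Almost every point of each slice through a generic point is generic. Therefore:
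\begin{itemize}
\item[(G)] If $f_0$ is generic and $f\in V_m$, there are $t_k\downarrow0$ and $f_k\to f$ in $V_m$ such that every $f_0+t_kf_k$ is generic.
\end{itemize}

\subsection{Linear response}

Fix a good region $A=A[f_0]$, with anchored part $\Sigma$. Put $\vartheta=\langle\p_s,\nu\rangle>0$ on $\p A$. Choose a vector field $N$ near $\Sigma$ with $\langle N,\nu\rangle=1$ on $\Sigma$ and $N=\vartheta(z)^{-1}\p_s$ on $\Gamma$ near $\p A$. We take graphs over compact subsets of $\Sigma$ along the flow of $N$. A graph with boundary value $\vartheta f$ then spans $\p A[f_0+f]$. For $f\in V$ let
\[
\cT_f=\{\varphi\in C_c^\infty(\Sigma):\varphi|_{\p A}=\vartheta f\}.
\]

Let $\cA(u)$ be the area of the graph of $u$. We only use its increments under compactly supported changes of $u$. Its Hessian $B=\cA''(0)$ is a symmetric form, defined when one argument has compact support. Since $\Sigma$ is minimal, its mean curvature linearizes to $L$, and
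\begin{equation}\label{eq:B}
B(a,b)=\int_\Sigma\langle\nabla a,\nabla b\rangle-(|\II|^2+\mathrm{Ric}(\nu,\nu))ab
\qquad\text{if $a$ or $b$ vanishes on }\p A.
\end{equation}
Also $\cA'(0)\varphi=p(f)$ for $\varphi\in\cT_f$.

\begin{Proposition}\label{prop:response}
There is a linear map $V\ni f\mapsto v_f\in C^\infty(\Sigma)$ such that
\begin{equation}\label{eq:vf}
Lv_f=0,\qquad v_f|_{\p A}=\vartheta f,\qquad B(v_f,\varphi')=\Lambda(f,f')\quad(f'\in V,\ \varphi'\in\cT_{f'}).
\end{equation}
Let $t_k\downarrow0$ and $f_k\to f$ in some $V_m$. Near any compact subset of $\Sigma$, and for large $k$, the set $\p E(A[f_0+t_kf_k])$ is the graph of a function $u_k$, and $u_k/t_k\to v_f$ smoothly. The field $v_1$ belonging to $f=1$ is positive.
\end{Proposition}

\begin{proof}
Every subsequential limit of these minimizers has anchored part $\Sigma$. By (M3), the $u_k$ exist and tend smoothly to $0$ on compact sets. Since $u_k$ and $0$ both solve the minimal surface equation, $L_ku_k=0$ for linear operators $L_k\to L$.

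Replacing $u_k$ by $u_k+\varphi'$, with small $\varphi'\in\cT_{f'}$, gives a competitor for $A[f_0+t_kf_k+f']$. So $f'\mapsto\cA'(u_k)\varphi'$ is a supergradient, and \eqref{eq:super} gives
\begin{equation}\label{eq:flux}
\cA'(u_k)\varphi'-\cA'(0)\varphi'=t_k\Lambda(f,f')+o(t_k).
\end{equation}

Suppose first that $f_k=1$. Then $u_k\ge0$ by (M1). Choose one interior point in each of the finitely many components of $\Sigma$, and let $m_k$ be the sum of the values of $u_k$ there. The Harnack inequality and the maximum principle in a thin collar of $\p A$ give $u_k\le C(m_k+t_k)$ on each compact set. If $m_k/t_k\to\infty$ along a subsequence, then $u_k/m_k$ subconverges smoothly to a Jacobi field $w\ge0$ with $w\not\equiv0$ and $w|_{\p A}=0$. Dividing \eqref{eq:flux} with $f'=1$ by $m_k$, we get
\[
0=B(w,\varphi')=\int_{\p A}\vartheta\,\p_\eta w,
\]
contrary to the Hopf lemma. Hence $u_k=O(t_k)$ on compact sets. The same holds for $f_k=-1$. For general $f_k$, (M1) traps $u_k$ between the graphs belonging to $A[f_0\pm Ct_k]$, so again $u_k=O(t_k)$.

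By Schauder estimates $u_k/t_k$ subconverges smoothly, and by \eqref{eq:flux} every limit satisfies \eqref{eq:vf}. Since $V$ is dense, \eqref{eq:vf} prescribes the Cauchy data on $\p A$. So the limit is unique and depends linearly on $f$. Finally $v_1\ge0$ has positive boundary values, hence $v_1>0$.
\end{proof}

\section{Green kernel and conformal continuation}\label{sec:green}

\subsection{Construction of the Green kernel}

We keep the good region $A$ fixed. An \emph{anchored domain} is a compact smooth domain $D\subset\Sigma$, with boundary $\p A\sqcup\p'D$, all of whose components meet $\p A$. Such domains exhaust $\Sigma$. The following estimate is the key step.

\begin{Proposition}\label{prop:coercive}
For each anchored domain $D$ there is $C_D$ such that
\[
\|\varphi-v_f\|_{L^2(D)}\le C_D\|L\varphi\|_{L^2(D)}
\]
for all $f\in V$ and all $\varphi\in\cT_f$ supported in $D$.
\end{Proposition}

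\begin{proof}
Put $w=\varphi-v_f$ and $e=\int_\Sigma wL\varphi$. Then $w|_{\p A}=0$ and $Lw=L\varphi$. We claim that for every anchored domain $D_1$,
\begin{equation}\label{eq:L1}
\|w\|_{L^1(D_1)}^2\le C_{D_1}e,
\end{equation}
with a constant independent of $f$ and $\varphi$.

\emph{Step 1: an almost minimizing competitor.} Let $t\downarrow0$ along a sequence for which $E(A[f_0+tf])$ converges to a minimizer $E$ for $A$. Let $u_t$ be the corresponding graph functions. Replacing $u_t$ by $u_t-t\varphi=-tw+o(t)$ gives a competitor $F_t$ for $A$. Since $\Lambda(f,f)=B(v_f,\varphi)$, \eqref{eq:taylor} gives
\begin{align*}
\cP_A(F_t)&=S(A[f_0+tf])+\cA(u_t-t\varphi)-\cA(u_t)\\
&=S(A)+\tfrac{t^2}2B(v_f,\varphi)-t^2B(v_f,\varphi)+\tfrac{t^2}2B(\varphi,\varphi)+o(t^2)\\
&=S(A)+\tfrac{t^2}2e+o(t^2).
\end{align*}
In the last line we used $B(w,\varphi)=e$, which follows from \eqref{eq:B}.

\emph{Step 2: one-sided competitors.} By (M1) and the minimality of $E$, both $\cP_A(F_t\cup E)$ and $\cP_A(F_t\cap E)$ are at most $\cP_A(F_t)$. Near $D_1$ these sets are bounded by the graphs of $\max(u_t-t\varphi,0)$ and $\min(u_t-t\varphi,0)$. After division by $t$ these functions are uniformly Lipschitz and converge in $H^1$ to $w_-$ and $-w_+$, where $w_\pm=\max(\pm w,0)$.

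\emph{Step 3: moving the boundary.} Since $v_1>0$, the operator $L$ obeys the maximum principle on $D_1$. Let $\psi$ solve
\[
L\psi=-\eps\ \text{ in }D_1,\qquad\psi=\vartheta\ \text{ on }\p A,\qquad\psi=0\ \text{ on }\p'D_1.
\]
By the Hopf lemma for $\eps=0$, we can fix $\eps>0$ so that the outer normal derivative of $\psi$ on $\p'D_1$ is negative. Extend $\psi$ by zero. Integration by parts in \eqref{eq:B} gives
\begin{equation}\label{eq:psi}
B(w_\pm,\psi)\le-\eps\int_{D_1}w_\pm.
\end{equation}
For $\sigma\in\R$, add $t\sigma\psi$ to either graph from Step 2. The result is a competitor for $A[f_0+t\sigma]$. We expand its area to second order and compare with \eqref{eq:taylor}. The terms $S(A)+t\sigma p(1)$ cancel, and we are left with
\[
\tfrac{\sigma^2}2\Lambda(1,1)\le\tfrac12e\mp\sigma B(w_\pm,\psi)+\tfrac{\sigma^2}2B(\psi,\psi)
\qquad\text{for all }\sigma\in\R.
\]
Thus $B(w_\pm,\psi)^2\le(B(\psi,\psi)-\Lambda(1,1))\,e$. Together with \eqref{eq:psi} this proves \eqref{eq:L1}.

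Now let $D_1$ be a neighborhood of $D$. Elliptic estimates for the Dirichlet problem and \eqref{eq:L1} give
\[
\|w\|_{L^2(D)}^2\le C\|w\|_{L^1(D_1)}^2+C\|L\varphi\|_{L^2}^2
\le C\|w\|_{L^2(D)}\|L\varphi\|_{L^2}+C\|L\varphi\|_{L^2}^2.
\]
The proposition follows.
\end{proof}

By a \emph{symmetric Green kernel} of $L$ we mean a symmetric distribution $G(x,y)$ on $\Sigma^{\Int}\times\Sigma^{\Int}$ with $L_xG=\delta_{\mathrm{diag}}$. On a small ball it differs from the Dirichlet Green kernel of the ball by a solution of the elliptic equation $(L_x+L_y)u=0$, which is smooth. So $G$ is smooth off the diagonal and has the usual pole of order $n-2$.

\begin{Theorem}\label{thm:green}
There is a unique continuous operator $G\colon L^2_c(\Sigma)\to L^2_{\mathrm{loc}}(\Sigma)$ with
\begin{equation}\label{eq:G}
G(L\varphi)=\varphi-v_f\qquad(f\in V,\ \varphi\in\cT_f).
\end{equation}
Its kernel is a symmetric Green kernel of $L$. For each anchored domain $D$, the functions $L\varphi$ in \eqref{eq:G} with $\varphi$ supported in $D\setminus\p'D$ are dense in $L^2(D)$.
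\end{Theorem}

\begin{proof}
Let $u\in L^2(D)$ be orthogonal to these functions. Taking $f=0$ shows that $Lu=0$, and that $u$ is smooth up to $\p A$ and vanishes there. General $f$ then gives $\p_\eta u=0$, so $u=0$. This proves density.

By Proposition \ref{prop:coercive}, \eqref{eq:G} defines a bounded operator on each $L^2(D)$. By density these operators are compatible as $D$ grows. They define $G$, and $LG=I$. Finally, by \eqref{eq:B} and \eqref{eq:vf},
\[
\int_\Sigma(\varphi-v_f)L\varphi'=B(\varphi,\varphi')-\Lambda(f,f')
\qquad(\varphi\in\cT_f,\ \varphi'\in\cT_{f'}),
\]
and the right side is symmetric.
\end{proof}

One consequence is a Runge property.

\begin{Lemma}\label{lem:runge}
Let $x\in\Sigma^{\Int}$ and let $H$ be a homogeneous harmonic polynomial of degree $d$ on $T_x\Sigma$. There is $f\in V$ such that $v_f-H$ vanishes to order $d+1$ at $x$, in normal coordinates.
\end{Lemma}

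\begin{proof}
Let $\mu$ be a distribution of order at most $d$, supported at $x$, that annihilates every $v_f$. It suffices to show that $\mu(H)=0$. Define a distribution $u$ on $\Sigma^{\Int}$ by $u(\chi)=\mu(G\chi)$. Then $Lu=\mu$. By \eqref{eq:G} and density, $u$ vanishes in a collar of $\p A$ that misses $x$. By unique continuation $u$ is supported at $x$. Hence $\mu$ annihilates every formal power series solution of $Lv=0$ at $x$. Such a solution with leading term $H$ exists, because the Euclidean Laplacian is surjective on polynomials.
\end{proof}

\subsection{Continuation from the boundary}\label{sec:cont}

We use the following result.

\begin{Theorem}[{\cite[Theorem 2.1(i)]{CFKU}, after \cite{OAI}}]\label{thm:local}
Let $U\subset\R^n$, $n\ge3$, be a neighborhood of $0$, and let $U_-\subset U$ be one side of a smooth hypersurface through $0$. Let $\hat h_1,\hat h_2$ be smooth metrics on $U$ that agree on $U_-$ and for which the coordinate functions are harmonic. Suppose that the operators $-\Delta_{\hat h_j}$ have symmetric Green kernels $\hat G_j$ on $U\times U$ that agree on $U_-\times U_-$. Then $\hat h_1=\hat h_2$ near $0$.
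\end{Theorem}

In the notation of \cite{CFKU} this is the case $\omega_j=1$, $b_j=0$, $U_j=V_j=x$, with $H=0$ for $y\in U_-$ and $H=\hat G_1-\hat G_2$ for $x\in U_-$. The theorem there is local and is stated for a two-sided Green kernel, which in that paper comes from a Dirichlet problem. The properties of the kernel listed in \cite[Section 2]{CFKU} are local $L^2$ boundedness, the two inverse identities and the bounds (2.4). They are unaffected by adding a smooth function that is harmonic in each variable, so they hold for every symmetric Green kernel.

From here to the end of Section \ref{sec:diff} we assume (H) together with
\begin{itemize}
\item[(C)] the identification of $\Gamma_1$ with $\Gamma_2$ extends to an isometry between neighborhoods of these sets.
\end{itemize}
We identify these neighborhoods. Condition (C) will be removed in Section \ref{sec:limit}.

The two manifolds have the same good and generic regions, and the same forms $p$ and $\Lambda$. For a good region $A$ the anchored parts $\Sigma_1,\Sigma_2$ therefore have the same conormal. So they share an open collar $W$ of $\p A$, with $\p A\subset W$. We shrink $W$ so that $\overline W$ is an anchored domain in the common part, and use the same field $N$ near it. By \eqref{eq:vf} and unique continuation, $v_f^{(1)}=v_f^{(2)}$ on $W$. By Theorem \ref{thm:green}, $G_1=G_2$ on $W\times W$.

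\begin{Proposition}\label{prop:conformal}
There are an open set $\Sigma_1'\subset\Sigma_1$ containing $W$, all of whose components meet $\p A$, an embedding $\Phi\colon\Sigma_1'\to\Sigma_2$ equal to the identity on $W$, and a smooth function $c>0$ such that
\begin{equation}\label{eq:conf}
\Phi^*h_2=c^{-4/(n-2)}h_1,\qquad v_f^{(2)}\circ\Phi=c\,v_f^{(1)}\quad(f\in V).
\end{equation}
The graph of $\Phi$ is closed in $\Sigma_1\times\Sigma_2$.
\end{Proposition}

\begin{proof}
We identify points by their Green functions, as in \cite{LTU}. Put $\omega_j=v_1^{(j)}>0$ and
\[
\hat h_j=\omega_j^{4/(n-2)}h_j,\qquad\hat G_j(x,y)=\frac{G_j(x,y)}{\omega_j(x)\omega_j(y)}.
\]
Since $\omega_jL_j(\omega_ju)=-\dv(\omega_j^2\nabla u)$, the kernel $\hat G_j$ is a symmetric Green kernel of $-\Delta_{\hat h_j}$. Fix an open set $W_0\Subset W\setminus\p A$ that meets every component of $W$. By unique continuation and the form of the pole, the map $x\mapsto\hat G_j(x,\cdot)|_{W_0}$ is injective on $\Sigma_j^{\Int}$. For the same reason the differentials $d_x\hat G_j(x,w)$, $w\in W_0$, span $T_x^*\Sigma_j$ when $x\notin W$.

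Consider all isometries $\Psi$ between open subsets of $(\Sigma_1^{\Int},\hat h_1)$ and $(\Sigma_2^{\Int},\hat h_2)$ such that $\hat G_2(\Psi(x),\cdot)=\hat G_1(x,\cdot)$ on $W_0$. By injectivity they fit together, along with the identity of $W$, into one injective isometry. Let $\Phi$ be its restriction to the union $\Sigma_1'$ of those components of its domain that meet $\p A$. Unique continuation in the second variable gives $\hat G_2(\Phi x,\Phi x')=\hat G_1(x,x')$ for $x,x'\in\Sigma_1'$. The harmonic functions $v_f^{(j)}/\omega_j$ also correspond under $\Phi$. This is \eqref{eq:conf}, with $c=(\omega_2\circ\Phi)/\omega_1$.

Let $(x,y)\in\Sigma_1\times\Sigma_2$ be a limit point of the graph. If $x$ or $y$ lies in $W$, then $x=y\in W$. Otherwise, choose $n$ linear combinations of the functions $\hat G_j(\cdot,w)$, $w\in W_0$, with the same coefficients for $j=1,2$, that are coordinates both near $x$ and near $y$. They identify neighborhoods of $x$ and $y$, disjoint from $\overline{W_0}$, with one ball $U\subset\R^n$. Let $O\subset U$ be the set on which $\Phi$ is defined and is the identity in these charts. It is open and nonempty.

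If $O\ne U$, some ball in $O$ has a boundary point $q\in U\setminus O$. Theorem \ref{thm:local} gives $\hat h_1=\hat h_2$ near $q$. Then $\hat G_1(\cdot,w)=\hat G_2(\cdot,w)$ near $q$ for $w\in W_0$, by unique continuation. So $q\in O$, a contradiction. Hence $O=U$ and $y=\Phi(x)$.
\end{proof}

\section{Recovery of the metric along minimizers}\label{sec:metric}

\subsection{Differentiating the conformal map}\label{sec:diff}

Let $A=A[f_0]$ be generic, let $f\in V$, and write $v=v_f^{(1)}$. Take generic regions $A_k=A[f_0+t_kf_k]$ as in (G). Let $\Phi_k\colon\Sigma_{1,k}'\to\Sigma_{2,k}$ be their maps from Proposition \ref{prop:conformal}. Let $X_{j,k}$ parametrize the graphs in $\Sigma_{j,k}$ over compact subsets of $\Sigma_j$. By the \emph{variation} of a quantity we mean the limit of its difference quotients with respect to $t_k$.

\begin{Lemma}\label{lem:variation}
On each compact subset of $\Sigma_1'$ the map $\Phi_k\circ X_{1,k}$ is defined for large $k$. Along a subsequence, $X_{1,k}$ and $\Phi_k\circ X_{1,k}$ have variations in $C^\infty_{\mathrm{loc}}$ of the form
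\[
v\nu_1+Z\qquad\text{and}\qquad cv\nu_2+d\Phi(Z+Y),
\]
where $Z$ and $Y$ are tangent to $\Sigma_1'$ and $Y$ vanishes to infinite order on $\p A$.
\end{Lemma}

\begin{proof}
Where it is defined, $\tilde\Phi_k=X_{2,k}^{-1}\Phi_kX_{1,k}$ is conformal for the metrics $X_{j,k}^*g_j$. By Proposition \ref{prop:response} these metrics equal $h_j+O(t_k)$ in $C^\infty_{\mathrm{loc}}$. Moreover $\tilde\Phi_k$ is the identity near $\p A$.

For $n\ge3$ the transformation law of the Schouten tensor expresses the third derivatives of a conformal map as smooth functions of its $2$-jet and of the $2$-jets of the metrics. So along a curve in $\Sigma_1'$ starting on $\p A$, the $2$-jets of $\tilde\Phi_k$ and $\Phi$ solve ordinary differential equations that differ by $O(t_k)$, with the same initial value. By Gronwall's inequality they differ by $O(t_k)$ as long as $\tilde\Phi_k$ is defined. In particular $\tilde\Phi_k$ stays in a small compact neighborhood of the image of the curve under $\Phi$. Since the graph of $\Phi_k$ is closed, $\tilde\Phi_k$ is defined along the whole curve.

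The estimate is uniform on compact sets. Differentiating the system gives $\tilde\Phi_k-\Phi=O(t_k)$ in $C^\infty_{\mathrm{loc}}$. So a subsequence has a variation, and the normal components are given by Proposition \ref{prop:response} and \eqref{eq:conf}. The two maps in the statement agree near $\p A$ for each $k$, so their variations agree to infinite order on $\p A$.
\end{proof}

We identify $\Sigma_1'$ with its image under $\Phi$, so that $h_2=\lambda h_1$ with $\lambda=c^{-4/(n-2)}$. Recall that under a variation $v\nu+Z$ of a hypersurface,
\begin{equation}\label{eq:var}
\dot h=2v\,h(\II\,\cdot,\cdot)+\mathcal L_Zh,\qquad
\dot\II=-\nabla\,\mathrm{grad}\,v-v\big(\II^2+R(\cdot,\nu)\nu\big)+\mathcal L_Z\II.
\end{equation}

\begin{Lemma}\label{lem:shape}
For every generic region, $\II_1=c\,\II_2$ on $\Sigma_1'$, and $Y=0$ for every $f\in V$.
\end{Lemma}

\begin{proof}
Let $\mathcal KY$ be the trace-free part of $\mathcal L_Yh_1$. Each $\Phi_k$ is conformal and the $\II_j$ are trace-free, so \eqref{eq:var} gives
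\begin{equation}\label{eq:killing}
\mathcal KY=vT,\qquad T=2h_1((\II_1-c\,\II_2)\,\cdot,\cdot).
\end{equation}
The tensor $T$ is trace-free and independent of $f$. A conformal Killing field on a connected manifold of dimension $n\ge3$ is determined by its $2$-jet at one point. So \eqref{eq:killing} and the vanishing on $\p A$ determine $Y$, and $Y$ is linear in $f$. It remains to prove $T=0$.

Suppose that $T_0=T(x)\ne0$ at an interior point $x$, and use normal coordinates there. Let $\mathcal H_d$ be the space of homogeneous harmonic polynomials of degree $d$. By Lemma \ref{lem:runge} choose $f$, linearly in $H\in\mathcal H_d$, so that $v$ has leading term $H$. The $2$-jet of $Y$ at $x$ vanishes for all $H$ in a subspace whose codimension is bounded independently of $d$. The Euclidean operator $\mathcal K_0$ is injective on homogeneous vector fields of degree at least $3$. So for $H\ne0$ in this subspace, the leading term $Y_0$ of $Y$ has degree $d+1$ and $\mathcal K_0Y_0=HT_0$. Hence the constant coefficient system
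\begin{equation}\label{eq:system}
\mathcal K_0Y_0\in\mathbb C\,T_0\ \text{ pointwise},\qquad\Delta\mathcal K_0Y_0=0
\end{equation}
has at least $\dim\mathcal H_d-C$ independent homogeneous solutions of degree $d+1$. This number grows like $d^{n-2}$.

Now let $\zeta\in\mathbb C^n\setminus0$ be characteristic for \eqref{eq:system}. Then there are $a\in\mathbb C^n\setminus0$ and $b\in\mathbb C$ such that the trace-free part of the symmetric product of $\zeta$ and $a$ is $bT_0$, and $b\,\zeta\cdot\zeta=0$. This product has rank one or two, and $n\ge3$, so $b\ne0$. Thus $\zeta\cdot\zeta=0$, and evaluation on $(\zeta,\zeta)$ gives $T_0(\zeta,\zeta)=0$. The null cone is irreducible and $T_0$ is not a multiple of the metric. So the characteristic variety has dimension at most $n-2$.

The homogeneous solutions of \eqref{eq:system} are dual to the graded pieces of the $\mathbb C[\zeta]$-module presented by its symbol. This module is supported on the characteristic variety, so its Hilbert function is $O(d^{n-3})$. This contradicts the previous count.
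\end{proof}

\begin{Proposition}\label{prop:isometry}
For every generic region, $\Phi$ is an isometry onto its image, $\II_1=\II_2$, and the extension $P$ of $d\Phi$ with $P\nu_1=\nu_2$ is parallel along $\Sigma_1'$ and satisfies \eqref{eq:jets}.
\end{Proposition}

\begin{proof}
An identity known for all generic regions holds for every $A_k$, so by Lemma \ref{lem:variation} we may take its variation. Since $Y=0$, we may reparametrize near an interior point $x$ so that $Z=0$. Both variations are then normal, with speeds $v$ and $cv$.

By minimality both volume forms have zero variation. Hence so do $\lambda$ and $c=\lambda^{-(n-2)/4}$. The identity of Lemma \ref{lem:shape} therefore gives $\dot\II_1=c\,\dot\II_2$. By Lemma \ref{lem:runge} choose $v$ with a nonzero quadratic leading term at $x$. Then \eqref{eq:var} gives
\[
h_1^{-1}D^2v=c^2\lambda^{-1}h_1^{-1}D^2v\qquad\text{at }x.
\]
So $c^2=\lambda=c^{-4/(n-2)}$, which forces $c=1$.

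Thus both fundamental forms agree, and $P$ is parallel by the Gauss and Weingarten formulas. It follows that $P$ intertwines $R_1(\xi,\xi')$ and $R_2(P\xi,P\xi')$ for tangent vectors $\xi,\xi'$. The variation of $\II_1=\II_2$ with $v=v_1^{(1)}>0$ shows, by \eqref{eq:var}, that it intertwines the operators $R_j(\cdot,\nu_j)\nu_j$. By the curvature symmetries, \eqref{eq:jets} holds for $l=0$.

Suppose that \eqref{eq:jets} holds for some $l$ and all generic regions. Since $P$ is parallel, we may differentiate it covariantly in tangential directions. The two variation fields correspond under $P$, and hence so do their covariant derivatives along $\Sigma_1'$. These derivatives determine the covariant variations of the tangent vectors and of the unit normal. So $P$ has zero covariant variation, and the variation of \eqref{eq:jets} reads
\[
v\,P^*(\nabla_{\nu_2}\nabla^lR_2)=v\,\nabla_{\nu_1}\nabla^lR_1.
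\]
Taking $v>0$ gives \eqref{eq:jets} for $l+1$.
\end{proof}

Next we show that a regular point of one minimizer cannot correspond to a singular point of the other.

\begin{Lemma}\label{lem:closed}
For a generic region, let $x_i\in\Sigma_1'$ satisfy $x_i\to x\in\Sigma_1$ and $\Phi(x_i)\to y\in M_2^{\Int}$. Then $x\in\Sigma_1'$. If $M_1,M_2$ are compact with strictly mean convex boundaries, then $\Sigma_1'=\Sigma_1$ and $\Phi(\Sigma_1)=\Sigma_2$.
\end{Lemma}

\begin{proof}
We may assume $x\notin\p A$. Fix a small $r>0$ and then a large $i$, so that $x$ lies in the geodesic ball $B_r(x_i)\subset\Sigma_1$. Develop its radial geodesics into $M_2$, starting from $\Phi(x_i)$ and $P(x_i)$. This gives a smooth map $F\colon\overline{B_r(x_i)}\to M_2^{\Int}$.

Let $r'\le r$ be maximal with $B_{r'}(x_i)\subset\Sigma_1'$. On this ball $F=\Phi$, because $P$ is parallel. So $F$ is an isometric immersion on the closed ball, with image in the boundary of the minimizer. By Lemma \ref{lem:half} the image consists of regular points, and so it lies in $\Sigma_2$. Since the graph of $\Phi$ is closed, $\overline{B_{r'}(x_i)}\subset\Sigma_1'$. Hence $r'=r$ and $x\in\Sigma_1'$.

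In the compact case the points $\Phi(x_i)$ always subconverge, and by (M2) the limit lies in $M_2^{\Int}$ or in $\p A\subset\Sigma_2$. So $\Sigma_1'$ is open and closed in $\Sigma_1$, and it meets every component. The same argument applies to $\Phi^{-1}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:each} and \ref{thm:arbitrary}}\label{sec:limit}

Assume (H) and let $A$ be any region in $\Gamma$. Proposition \ref{prop:collar} gives metrics $g_{j,k}\to g_j$ that satisfy (H) and (C) on a neighborhood of $\overline A$ in $\Gamma$. For each $k$ choose a region $A_k$ that is generic for these metrics, with $A_k\to A$ smoothly. By (M3) we may assume that minimizers $E_{j,k}$ for $A_k$ converge to minimizers $E_j$ for $A$. Let $\Phi_k$ and $P_k$ be the maps of Proposition \ref{prop:isometry}. By (C), along $\p A_k$ the map $P_k$ is the boundary identification of the $k$th pair, and this converges to $P_\Gamma$.

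\begin{proof}[Proof of Theorem \ref{thm:each}]
For large $k$ the boundaries are still strictly mean convex. By Lemma \ref{lem:closed}, $\Phi_k$ is an isometry of $\Sigma(E_{1,k})$ onto $\Sigma(E_{2,k})$. The equations $d\Phi_k=P_k$ and $\nabla P_k=0$ bound all derivatives of $(\Phi_k,P_k)$ on the graphs over compact subsets of $\Sigma(E_1)$. A subsequence therefore converges smoothly to an isometric immersion $\Phi\colon\Sigma(E_1)\to M_2$, with a parallel extension $P$ of $d\Phi$ that satisfies \eqref{eq:jets}.

The image of $\Phi$ lies in $\p E_2$. It consists of regular points by Lemma \ref{lem:half} and (M2), and so it lies in $\Sigma(E_2)$. Likewise $\Phi_k^{-1}$ subconverges to a map $\Sigma(E_2)\to\Sigma(E_1)$, and the two limits are inverse to each other. The relations for the normals and shape operators pass to the limit by (M3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arbitrary}]
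Lift $\alpha$ to curves $\alpha_k\to\alpha$ in $\Sigma(E_{1,k})$. Their developments $\bar\alpha_k$ converge smoothly to $\bar\alpha$. By transversality at $t=0$, they lie in $M_2^{\Int}$ for $t>0$ when $k$ is large. As long as $\alpha_k$ stays in the domain of $\Phi_k$, we have $\bar\alpha_k=\Phi_k\circ\alpha_k$, with parallel transport $P_k$. By Lemma \ref{lem:closed}, $\alpha_k$ never leaves this domain. So \eqref{eq:jets} holds along $\alpha_k$, and in the limit along $\alpha$.

For $t>0$ apply the same argument to $\alpha_k|_{[0,t]}$ followed by the short geodesics of $\Sigma(E_{1,k})$ issuing from $\alpha_k(t)$. In the limit we obtain an immersed $n$-ball in $\p E_2$ centered at $\bar\alpha(t)$. By Lemma \ref{lem:half}, $\bar\alpha(t)$ is regular. Since $\bar\alpha$ starts on $\p A$, it lies in $\Sigma(E_2)$.
\end{proof}

\section{Global rigidity}\label{sec:global}

We work in the setting of Theorem \ref{thm:each}. For each region $A$ in $\Gamma$ we fix the objects which that theorem provides, and denote the anchored part in $M_1$ by $\Sigma_A$. We must show that the maps for different regions fit together. The difficulty is that the $\Sigma_A$ need not foliate any open set. We proceed by layer stripping with small lenses, as in \cite{UV}.

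Embed $M_2$ in a closed Riemannian manifold $M_2'$ of the same dimension. Let $\mathcal I\to M_1$ be the bundle whose fiber at $x$ consists of the pairs $(y,P)$, where $y\in M_2'$ and $P\colon T_xM_1\to T_yM_2'$ is an isometry. A section along a submanifold is \emph{horizontal} if $dy=P$ on tangent vectors and $P$ is parallel. Horizontal sections over open sets are the $1$-jets of local isometries. Theorem \ref{thm:each} gives horizontal sections $\sigma_A$ along $\Sigma_A$, on which the smooth tensor valued functions
\[
\Theta_l=P^*\nabla^lR_2-\nabla^lR_1
\]
vanish. Let $\cV$ be the closure of $\bigcup_A\Sigma_A$. Call an open subset of $M_1$ \emph{resolved} if it lies in $\cV$ and carries a smooth horizontal section that agrees with every $\sigma_A$ wherever both are defined. Such a section is unique by density. So there is a largest resolved set $O$.

\subsection{Crossing a mean convex hypersurface}

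\begin{Proposition}\label{prop:strip}
Let $x_0$ lie in the interior of $\cV$ relative to $M_1$. Then $x_0\in O$ in each of the following cases.
\begin{enumerate}
\item[(i)] $x_0\in\Gamma$.
\item[(ii)] $x_0\in M_1^{\Int}$, and near $x_0$ there is a smooth function $\tau$ with $\tau(x_0)=0$ and $d\tau\ne0$ such that $\{\tau<0\}\subset O$ and $\{\tau>0\}$ has strictly mean convex boundary at $x_0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
In case (i) let $\tau$ be the distance to the boundary. Work in a small coordinate box $(x',\tau)$ centered at $x_0$. Define a smooth section $\sigma$ over the box by horizontal transport along the $\tau$-lines. In case (ii) start from the section over $\{\tau<0\}$. In case (i) start from $P_\Gamma$, which is horizontal along $\Gamma$ by Proposition \ref{prop:jets}.

Choose $K$ large and then $\eps>0$ small, and shrink the box. By strict mean convexity, the Hessians of $\tau-K\tau^2$ and of
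\[
\rho=\tau-K\tau^2+\eps|x'|^2
\]
then have trace at most $-c_0<0$ on every hyperplane, and $\p_\tau\rho\ge\frac12$. Both functions are strictly superharmonic on minimal hypersurfaces. In case (ii), therefore, every point of $\Sigma_A\cap\{\tau=0\}$ is a limit of points of $\Sigma_A\cap\{\tau<0\}$. So in both cases $\sigma_A=\sigma$ on $\Sigma_A\cap\{\tau=0\}$.

For small $\delta\in(0,1)$ the lens $U_\delta=\{\tau\ge0,\ \rho<\delta\}$ lies in $\cV$ and is relatively compact in the box. Using an orthonormal frame on the box, regard sections as maps into the orthonormal frame bundle of $M_2'$. Embed that compact manifold in a Euclidean space, and put
\[
m=\sup_A\ \sup_{\Sigma_A\cap U_\delta}|\sigma_A-\sigma|<\infty.
\]
We will show that $m=0$ for small $\delta$. The constants below do not depend on $A$ or $\delta$.

\emph{Step 1: $\sigma$ is almost horizontal.} The $\Theta_l$ vanish on the $\sigma_A$, and the $\Sigma_A$ are dense in $U_\delta$. So $|\Theta_0\circ\sigma|+|\Theta_1\circ\sigma|\le Cm$ on $U_\delta$. Let $\omega$ be the difference between the canonical and connection forms of $M_2'$, pulled back by $\sigma$, and those of the chosen frame on $M_1$. It measures the failure of $\sigma$ to be horizontal. We have $\omega(\p_\tau)=0$, and $\omega=0$ at $\tau=0$. Subtracting the two sets of structure equations and contracting with $\p_\tau$ gives
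\[
\p_\tau\omega=a\cdot\omega+b\cdot(\Theta_0\circ\sigma)
\]
with smooth coefficients $a,b$. The first derivatives of $\Theta_0\circ\sigma$ are bounded by $C(|\Theta_0\circ\sigma|+|\Theta_1\circ\sigma|+|\omega|)$. The $\tau$-line from $\{\tau=0\}$ to a point of $U_\delta$ stays in $U_\delta$. Gronwall's inequality, applied to this equation and to its $x'$-derivatives, gives
\begin{equation}\label{eq:omega}
|\omega|+|\nabla\omega|\le Cm\qquad\text{on }U_\delta.
\end{equation}

\emph{Step 2: the difference on $\Sigma_A$.} Horizontality is an equation $d\sigma=\mathsf H(x,\sigma)$, where $\mathsf H$ is a smooth vector valued $1$-form depending on a point of the frame bundle. The section $\sigma_A$ solves it along $\Sigma_A$, and $\sigma$ solves it up to a term linear in $\omega$. Because $\Sigma_A$ is minimal,
\[
\Delta_{\Sigma_A}\sigma_A=\mathrm{tr}_{T\Sigma_A}\big(\nabla_x\mathsf H+\p_\sigma\mathsf H\cdot\mathsf H\big)(x,\sigma_A),
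\]
with no term involving the second fundamental form. The same formula holds for $\sigma$ up to an error $O(|\omega|+|\nabla\omega|)$. Let $e$ be a component of $\pm(\sigma_A-\sigma)$. By \eqref{eq:omega},
\[
|\nabla e|+|\Delta e|\le Cm\qquad\text{on }\Sigma_A\cap U_\delta.
\]

\emph{Step 3: a maximum principle.} Suppose that $m>0$. On $\Sigma_A\cap U_\delta$ put
\[
s=\delta-\rho\in(0,\delta],\qquad w=e+\kappa m(\sqrt s-\sqrt\delta).
\]
Then $w\le0$ where $\tau=0$, and $\Delta s\ge c_0$. Since $2s|\nabla s|\le s^{1/2}|\nabla s|^2+s^{3/2}$, we can fix $\kappa$, independently of $A$ and $\delta$, so that
\[
\dv(s^2\nabla w)=2s\langle\nabla s,\nabla e\rangle+s^2\Delta e
+\kappa m\Big(\tfrac34s^{1/2}|\nabla s|^2+\tfrac12s^{3/2}\Delta s\Big)>0.
\]
The field $w_+s^2\nabla w$ is bounded and locally Lipschitz on $\Sigma_A$, and it vanishes where $s=0$ or $\tau=0$. By (M2) there are cutoffs $0\le\zeta_i\le1$ that vanish near the singular set, with $\zeta_i\to1$ almost everywhere and $\int|\nabla\zeta_i|\to0$. Integration by parts gives
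\[
\int_{\Sigma_A\cap U_\delta}\zeta_iw_+\dv(s^2\nabla w)
\le\sup|w_+s^2\nabla w|\int|\nabla\zeta_i|\longrightarrow0.
\]
Hence $w\le0$ and $e\le\kappa m\sqrt\delta$. Taking the supremum over $A$ and over the components gives $m\le C\sqrt\delta\,m$. This is impossible for small $\delta$.

Thus $m=0$, and $\omega=0$ on $U_\delta$ by \eqref{eq:omega}. So $\sigma$ resolves a neighborhood of $x_0$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:wedge} and \ref{thm:global}}

If a component of the regular part of a minimizer does not meet $\p A$, then by (M2) its closure is a closed minimal hypersurface.

\begin{proof}[Proof of Theorem \ref{thm:wedge}]
A closed minimal hypersurface cannot meet $\Omega$, by the maximum principle at a minimum point of $\tau$ on it. So for each of our chosen minimizers, $\p E_1\cap\Omega\subset\cV$. As $\Omega$ contains no $\Gamma$-shadow, $\Omega\subset\cV$. If the compact set $M_1\setminus O$ met $\Omega$, Proposition \ref{prop:strip} would give a contradiction at a point of $M_1\setminus O$ where $\tau$ is least. Hence $\Omega\subset O$. The resulting local isometry $\Omega\to M_2'$ maps a dense set into $M_2$, so its image lies in $M_2$. By construction it is the identity on $\Omega\cap\p M_1$.
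\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Suppose that $U$ is a shadow. Let $g_2=(1+\chi)g_1$, where $\chi\in C_c^\infty(U)$ is nonnegative and not zero. Then $S_2\ge S_1$, and the minimizers that avoid $U$ show that $S_2=S_1$. The volumes differ, so (b) fails.

Now assume (a), and let $M_2$ and $\iota$ be as in (b). By Lemma \ref{lem:convex}, $\p M_2$ is strictly mean convex. So we are in the setting of this section with $\Gamma=\p M_1$. There are no closed minimal hypersurfaces in $M_1$, so each $\Sigma_A$ is dense in the boundary of its minimizer. By (a), $\cV=M_1$.

By Proposition \ref{prop:strip}, $K=M_1\setminus O$ is a compact subset of $M_1^{\Int}$. Moreover, no smooth domain that locally contains $K$ can be strictly mean convex at a boundary point lying in $K$. This implies that the constant family $t\mapsto K$ is a weak set flow for mean curvature in the sense of \cite{HW}. Indeed, when a smooth barrier first touches $K$, its velocity towards $K$ is nonnegative and its mean curvature towards $K$ is nonpositive.

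The level set flow is the largest weak set flow. Hence $K\subset F_t(M_1)$ for all $t$, where $F_t(M_1)$ is the level set flow of the mean convex domain $M_1$ in a closed extension. By White's theorem \cite[Theorem 11.1]{Whi}, if $\bigcap_tF_t(M_1)$ is nonempty then its boundary is a closed minimal hypersurface. Therefore $K=\emptyset$.

We obtain a local isometry $\Phi\colon M_1\to M_2'$ that extends $\iota$ and has image in $M_2$. It is open at interior points, so it maps the interior to the interior. Thus $\Phi\colon M_1\to M_2$ is a covering map. Each point of $\p M_2$ has exactly one preimage, so $\Phi$ is an isometry.
\end{proof}

\appendix

\section{Boundary determination}\label{sec:boundary}

We recover the boundary jets from small minimal caps. Compare \cite{MK}, which treats the asymptotically hyperbolic case.

Near a boundary point $x_0=0$ write $g=dr^2+\gamma(x,r)$, extended smoothly to $r<0$. The mean curvature of the boundary is $H=-\p_r\log\sqrt{\det\gamma}\,|_{r=0}$. Let $q$ be a positive definite quadratic form and let $A_\eps=\{q<\eps^2\}$. Since $S(A_\eps)\le|A_\eps|=O(\eps^n)$, the density estimates show that a minimizer is empty in $\{C\eps<|(x,r)|<r_0\}$, for fixed $C$ and $r_0$. Discarding its outer part, we obtain a minimizer $E_\eps\subset\{|(x,r)|\le C\eps\}$.

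Suppose that $H(0)>0$. The small cylinders $\{q=t^2\}$ are strictly mean convex, so $E_\eps\subset\{q\le\eps^2\}$ by the maximum principle. By the implicit function theorem, this cylinder is foliated near $r=0$ by minimal graphs $r=t+\eps^2w_{\eps,t}(x/\eps)$ with boundary values $t$, where $t$ ranges over a fixed interval. As $\eps\to0$, smoothly on $\{q\le1\}$,
\[
w_{\eps,0}\longrightarrow w=\frac{H(0)}{\Delta_0q}(1-q),\qquad\Delta_0w=-H(0),
\]
where $\Delta_0$ is the Laplacian of $\gamma(0,0)$. The foliation calibrates the leaf $t=0$, which lies in $M$. So this leaf has area $S(A_\eps)$, and
\begin{equation}\label{eq:cap}
S(A_\eps)=|A_\eps|-\frac{\eps^{n+2}H(0)^2}{2\Delta_0q}\int_{q<1}(1-q)\,dV_{\gamma(0,0)}+o(\eps^{n+2}).
\end{equation}

\begin{Proposition}\label{prop:jets}
Under \textup{(H)}, $\gamma_1-\gamma_2$ vanishes to infinite order on $\Gamma$.
\end{Proposition}

\begin{proof}
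The leading order of \eqref{eq:cap}, at all base points, shows that the two area densities on $\Gamma$ agree. So $|A_\eps|$ is the same for both metrics. The next term, for all $q$, gives $H_1^{-2}\gamma_1^{-1}=H_2^{-2}\gamma_2^{-1}$ at $r=0$. Taking determinants, we find $H_1=H_2$ and $\gamma_1=\gamma_2$ there. In particular $w$ is the same for both metrics.

Suppose that $\gamma_2-\gamma_1=r^kT(x)+O(r^{k+1})$ with $k\ge1$. On either minimal cap $r=u(x)$, the ratio of the $g_2$-area element to the $g_1$-area element is
\[
1+\tfrac12u^k\,\mathrm{tr}\,T+u^{k+1}b(x)-\tfrac12u^kT(\nabla u,\nabla u)+O(\eps^{2k+4}),
\]
where $b$ is smooth and independent of the cap. Since $S_1=S_2$, the $g_2$-area minus the $g_1$-area is nonnegative on the $g_1$-cap and nonpositive on the $g_2$-cap. The two caps have the same limit $w$. So the order $\eps^{n+2k}$ gives $\mathrm{tr}\,T=0$ at every base point. The order $\eps^{n+2k+2}$ then gives
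\[
2b(0)\int w^{k+1}=\int w^kT(\nabla w,\nabla w)
=\frac{H(0)}{k+1}\,\frac{T^{ij}(0)\,\p_{ij}q}{\Delta_0q}\int w^{k+1}.
\]
Thus $T^{ij}(0)\,\p_{ij}q/\Delta_0q$ is independent of $q$, and $T(0)$ is a multiple of $\gamma(0,0)$. Being trace-free, it vanishes. Induction on $k$ completes the proof.
\end{proof}

\begin{Proposition}\label{prop:collar}
Assume \textup{(H)} and let $A$ be a region in $\Gamma$. There are an open set $\Gamma'$ with $\overline A\subset\Gamma'\subset\Gamma$, and metrics $g_{j,k}\to g_j$ equal to $g_j$ off a fixed compact set, that satisfy \textup{(H)} and \textup{(C)} on $\Gamma'$.
\end{Proposition}

\begin{proof}
Choose $0\le\chi\in C_c^\infty(\Gamma)$ with $\overline A\subset\Gamma'=\{\chi>0\}$. Attach the set $\{-\chi(x)/k\le r\le0\}$ to both manifolds, with the same metric. By Proposition \ref{prop:jets} this can be done smoothly. For large $k$ the new boundary over $\Gamma'$ is strictly mean convex, and (C) holds there.

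For a region in the new boundary over $\Gamma'$, the least area is an infimum over sets $E'$ in the attached piece. The quantity to be minimized is the cost of $E'$ in that piece and on its outer face, plus $S_j(A')$, where $A'\subset\Gamma'$ is the trace of $E'$ on $\{r=0\}$. Since $|S_j(A')-S_j(A'')|\le|A'\triangle A''|$, the equality $S_1=S_2$ extends to all Borel subsets of $\Gamma'$. So the new least areas agree. Finally, identify the enlarged manifolds with $M_j$ by diffeomorphisms that move points along the $r$-lines and tend to the identity.
\end{proof}

\begin{Lemma}\label{lem:convex}
Let $M_1,M_2$ be compact, with identified boundaries and equal least areas. If $\p M_1$ is strictly mean convex, then so is $\p M_2$.
\end{Lemma}

\begin{proof}
On the open set $\{H_2>0\}$ we have $H_2=H_1\ge\min H_1>0$, by Proposition \ref{prop:jets}. So this set is also closed. Suppose that its complement is nonempty, and take the base point there. Let $X$ be the $g_2$-unit field in the direction of $\p_r+Kr\,x\cdot\p_x$. Since $H_2\le0$ near $x_0$, for large $K$ we have $\dv X\ge0$ near $x_0$ in $M_2$. By the divergence theorem, the interior perimeter of $E_\eps$ is at least the area of its trace. Hence $S_2(A_\eps)=|A_\eps|_{g_2}$ for small $\eps$.

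Compare this with \eqref{eq:cap} for $g_1$, at all points of the complement. The leading order shows that the area densities agree there. The next term then gives $H_1=0$, a contradiction.
\end{proof}

\begin{thebibliography}{CMSW25}

\bibitem[ABN20]{ABN} S.~Alexakis, T.~Balehowsky and A.~Nachman. Determining a Riemannian metric from minimal areas. \emph{Adv. Math.} 366 (2020), 107025.

\bibitem[All75]{All} W.~K.~Allard. On the first variation of a varifold: boundary behavior. \emph{Ann. of Math.} 101 (1975), 418--446.

\bibitem[ALLS26]{ALLS} S.~Alvarez, T.~Lefeuvre, B.~Lowe and G.~A.~Smith. Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three. arXiv:2609.29470.

\bibitem[BCFK19]{BCFK} N.~Bao, C.~Cao, S.~Fischetti and C.~Keeler. Towards bulk metric reconstruction from extremal area variations. \emph{Classical Quantum Gravity} 36 (2019), 185002.

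\bibitem[BG72]{BG} E.~Bombieri and E.~Giusti. Harnack's inequality for elliptic differential equations on minimal surfaces. \emph{Invent. Math.} 15 (1972), 24--46.

\bibitem[BLST25]{BLST} L.~Busch, T.~Liimatainen, M.~Salo and L.~Tzou. Generalized boundary rigidity and minimal surface transform. arXiv:2510.23366.

\bibitem[CFKU26]{CFKU} C.~I.~C\^arstea, A.~Feizmohammadi, K.~Krupchyk and G.~Uhlmann. The anisotropic Calder\'on problem and its linearizations from local boundary measurements. arXiv:2612.32591.

\bibitem[Chi26]{Chi} C.-K.~K.~Chien. On evolution of mean curvature and minimal areas in general codimension for inverse problems. arXiv:2611.11837.

\bibitem[CLLT26]{CLLT} C.~I.~C\^arstea, M.~Lassas, T.~Liimatainen and L.~Tzou. Recovering a Riemannian manifold from minimal surface areas. arXiv:2610.13405.

\bibitem[CLT24]{CLT} C.~I.~C\^arstea, T.~Liimatainen and L.~Tzou. The Calder\'on problem on Riemannian surfaces and of minimal surfaces. arXiv:2406.16944.

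\bibitem[CMSW25]{CMSW} O.~Chodosh, C.~Mantoulidis, F.~Schulze and Z.~Wang. Generic regularity for minimizing hypersurfaces in dimension 11. Preprint, 2025.

\bibitem[DS02]{DS} F.~Duzaar and K.~Steffen. Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals. \emph{J. Reine Angew. Math.} 546 (2002), 73--138.

\bibitem[GSUZ26]{GSUZ} H.~Grebnev, P.~Stefanov, G.~Uhlmann and H.~Zhou. The linearized minimal surfaces problem. arXiv:2606.24682.

\bibitem[HS79]{HS79} R.~Hardt and L.~Simon. Boundary regularity and embedded solutions for the oriented Plateau problem. \emph{Ann. of Math.} 110 (1979), 439--486.

\bibitem[HS85]{HS85} R.~Hardt and L.~Simon. Area minimizing hypersurfaces with isolated singularities. \emph{J. Reine Angew. Math.} 362 (1985), 102--129.

\bibitem[HW23]{HW} O.~Hershkovits and B.~White. Avoidance for set-theoretic solutions of mean-curvature-type flows. \emph{Comm. Anal. Geom.} 31 (2023), 31--67.

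\bibitem[LTU03]{LTU} M.~Lassas, M.~Taylor and G.~Uhlmann. The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary. \emph{Comm. Anal. Geom.} 11 (2003), 207--221.

\bibitem[MK24]{MK} J.~Marx-Kuo. An inverse problem for renormalized area: determining the bulk metric with minimal surfaces. arXiv:2401.07394.

\bibitem[Ope26]{OAI} OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch. Preprint, 2026, github.com/openai/math.

\bibitem[RT06]{RT} S.~Ryu and T.~Takayanagi. Aspects of holographic entanglement entropy. \emph{J. High Energy Phys.} 2006, no.~8, 045.

\bibitem[Sim83]{Sim} L.~Simon. \emph{Lectures on Geometric Measure Theory}. Australian National University, 1983.

\bibitem[SW89]{SW} B.~Solomon and B.~White. A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals. \emph{Indiana Univ. Math. J.} 38 (1989), 683--691.

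\bibitem[UV16]{UV} G.~Uhlmann and A.~Vasy. The inverse problem for the local geodesic ray transform. \emph{Invent. Math.} 205 (2016), 83--120.

\bibitem[Vil09]{Vil} C.~Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

\bibitem[Wan20]{Wan} Z.~Wang. Deformations of singular minimal hypersurfaces I, isolated singularities. Preprint, 2020.

\bibitem[Whi00]{Whi} B.~White. The size of the singular set in mean curvature flow of mean-convex sets. \emph{J. Amer. Math. Soc.} 13 (2000), 665--695.

\end{thebibliography}

\end{document}
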